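\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumerate}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RNN}{\mathbb{R}^{N\times N}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\per}{\operatorname{Per}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\lc}{\lambda_{\rm c}}

\title[Symmetry and symmetry breaking of singular minimizers]{Symmetry and symmetry breaking of singular minimizers in nonlinear elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask whether Ball's radial cavitating solution minimizes the elastic energy among all deformations with the same boundary values. For planar isotropic polyconvex materials, we prove that it does so at every supercritical load if and only if its boundary stress is a concave function of the load. An analogous criterion holds in three dimensions for densities that depend on the sum and the product of the principal stretches. For more general densities we obtain a necessary condition and a sufficient one. The necessary condition fails for standard three-dimensional polyconvex densities with growth exponent $2<p<3$, including some compressible Ogden materials. For these, finitely many cavities store less energy than any radial deformation, and cavitation starts strictly below the radial critical load. For two other families of materials we solve the model that penalizes the volume and the perimeter of the cavities: minimizers open at most one cavity, and it is a ball.
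\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
The variational theory of cavitation begins with Ball \cite{ball}, who minimized
\begin{equation}\label{eq:energy}
y\mapsto\int_B W(Dy)\d x,\qquad y(x)=\lambda x\ \text{ on }\partial B,
\end{equation}
among radial deformations of the unit ball $B\subset\R^N$. He found a critical load $\lc$. For $\lambda\le\lc$ the radial minimizer is homogeneous, while for $\lambda>\lc$ it opens a spherical cavity at the center.

Later theories drop the symmetry assumption \cite{ms,ss.flaw}. In the model of Bresciani and Friedrich \cite{bf}, the number, position and shape of the cavities are all unknowns, and their volume and perimeter are penalized. That paper proves the existence of minimizers and studies their core-radius approximation, with numerical simulation in view. These theories do not say what the minimizers are, even for the data in \eqref{eq:energy}. Is Ball's solution a minimizer once symmetry is not imposed? Is $\lc$ the load at which cavitation really begins?

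\subsection{Relevant literature}
The radial problem is well understood \cite{ball,siva,siva.field,stuart}. The question of global minimality is recorded as open by Sivaloganathan and Spector \cite{ss.nec}, and again by Koski and Onninen \cite{ko}.

The affirmative results known to us prescribe the hole. They treat incompressible deformations with one singularity at the center \cite{ss.inc}, shells \cite{ss.sym}, and the $p$-harmonic energy on planar annuli \cite{ko}. Henao and Serfaty \cite{hs} analyze the interaction of cavities at the critical exponent $p=N$. Lower bounds for the true critical load are given in \cite{mss,bz,bd}.

In the negative direction, James and Spector \cite{js} showed that, for a class of materials, the radial solution is unstable with respect to filamentary voids. Such voids open along a segment. They are excluded in the range $p>N-1$ of the existence theory.

Two further lines of work matter here. Idiart \cite{idiart} observed that laminates of infinite rank reproduce the hydrostatic response of a hollow sphere, and such laminates are applied to cavitation in \cite{lin}. Very recently, Agazzi et al.\ \cite{agazzi} proved that \v{S}ver\'ak's function on $\R^{2\times2}$ is quasiconvex, thereby settling Iwaniec's conjecture. They project one component of the map onto a convex gradient constraint. A related use of obstacle problems appears in \cite{oss}.

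\subsection{Contributions of the paper}
We show that the answer to both questions depends on the material, and we identify the quantity that decides it. Let $v$ and $w$ be the hoop and radial stretches of Ball's solution, and let $\mu(v)$ be the difference of its principal Kirchhoff stresses divided by $v-w$.

If $N=2$, or if $N=3$ and $W$ depends only on the sum and the product of the principal stretches, then Ball's solution is a global minimizer for all $\lambda>\lc$ if and only if $\mu$ is nondecreasing (Theorem \ref{thm:criterion}). For $N=2$, this means that the nominal stress on $\partial B$ is concave in $\lambda$. The criterion combines a necessary condition (Theorem \ref{thm:breaking}) with a sufficient one (Theorem \ref{thm:symmetry}), both valid for more general densities.

In Theorem \ref{thm:model} we evaluate these conditions for
\begin{equation}\label{eq:model}
W(F)=\frac1p\big(\sigma_1^q+\dots+\sigma_N^q\big)^{p/q}+h(\det F),\qquad 1<p<N,\quad q\ge1,
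\end{equation}
where the $\sigma_i$ are the singular values of $F$ and $h$ is convex. The outcome includes the following.
\begin{itemize}
\item Symmetry breaks for the three-dimensional Ogden materials $q=p\in(2,3)$ when $h''(\lc^3)$ is small. It breaks for \emph{every} $h$ if $N=3$ and $q\ge6$, and for the planar energy $|F|^p/p+h(\det F)$ if $p\le3/2$. In all these cases the true critical load is strictly smaller than $\lc$.
\item Symmetry holds at all loads and for every $h$ if $q=1$, and for planar Ogden materials.
\item Symmetry holds at all large loads, whatever $p$, $q$ and $h$ are.
\end{itemize}
Theorem \ref{thm:surface} draws the consequences for the model in \cite{bf}.

The necessary condition comes from replacing a thin spherical shell by a laminate of rank $N$. The two energies agree up to second order in the thickness, and we compute the third-order term. The sufficient condition comes from a calibration built on a sharp inequality for the determinant (Proposition \ref{prop:L}). For $N=2$ this inequality follows from \cite{agazzi}. For $N=3$ we keep their projection idea, but we project the whole map onto a convex body in $\R^{3\times3}$ bounded by a cubic hypersurface.

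\subsection{Discussion and outlook}
For general three-dimensional densities, a gap remains between our two conditions. For instance, they do not decide the case $q=2\le p$ of \eqref{eq:model} at loads near $\lc$. When symmetry breaks, we do not determine the minimizers or the least number of cavities needed, and we do not claim that Ball's solution fails to be a local minimizer. The results also matter for computations. A scheme with one central flaw point cannot see the competitors constructed here, so the freedom to choose the flaw points in \cite{bf} should be retained.

\subsection{Structure of the paper}
Section \ref{sec:setting} contains the setting and the main results, and Section \ref{sec:prelim} some preliminary facts. The inequality for the determinant is proved in Section \ref{sec:L}, and the general theorems in Section \ref{sec:proof}. Section \ref{sec:examples} treats the densities \eqref{eq:model}. An elementary inequality is deferred to the Appendix.

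\subsection{Notation}
Throughout, $N\in\{2,3\}$, the set $\Omega\subset\R^N$ is bounded and open, and $B=B(0,1)$. Lebesgue measure is denoted by $|\cdot|$. For $F\in\RNN$ we write $\|F\|_1$ for the sum of the singular values, $\|F\|_\infty$ for the largest one, and $|F|$ for the Frobenius norm. Recall that $F:H\le\|F\|_1\|H\|_\infty$.

\section{Setting and main results}\label{sec:setting}

\subsection{Variational model and radial solutions}
We set $W(F)=+\infty$ if $\det F\le0$. For $\det F>0$ we assume:
\begin{enumerate}[(W1)]
\item \emph{Isotropy:} $W(F)=\Phi(\sigma_1,\dots,\sigma_N)$, where $\Phi\in C^\infty((0,\infty)^N)$ is symmetric and bounded below, and $\Phi_{NN}>0$. Subscripts denote partial derivatives.
\item \emph{Polyconvexity:} $W(F)=\widehat W(F,\det F)$ with $\widehat W\colon\RNN\times(0,\infty)\to\R$ convex.
\end{enumerate}

\begin{definition}[Deformations]
For $\lambda>0$, let $\mathcal Y_\lambda(\Omega)$ be the class of all $y\in\lambda\,\id+W^{1,1}_0(\Omega;\R^N)$ with $\det Dy>0$ almost everywhere. The cavity volume of $y$ is $V(y)\coloneqq\lambda^N|\Omega|-\int_\Omega\det Dy\d x$. A map $y\in\mathcal Y_\lambda(B)$ is radial if $y(x)=\rho(|x|)x/|x|$ with $\rho\in W^{1,1}(0,1)$ increasing and $\rho(0)\ge0$.
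\end{definition}

No invertibility is required, so our lower bounds apply to all the usual classes of cavitating maps. As is customary, we describe Ball's solutions with the hoop stretch as the independent variable. Derivatives of $\Phi$ written without arguments are evaluated at $(v,\dots,v,w(v))$.

\begin{definition}[Cavitating branch]\label{def:branch}
A cavitating branch consists of $\lc>0$ and a smooth function $w\colon[\lc,\infty)\to(0,\infty)$ such that $w(\lc)=\lc$, $w(v)<v$ for $v>\lc$, the product $v^{N-1}w(v)$ is bounded, and $S(v)\coloneqq\Phi_N$ satisfies
\begin{equation}\label{eq:ode}
(v-w)S'=(N-1)(S-\Phi_1),\qquad T(v)\coloneqq v^{1-N}S(v)\to0\quad\text{as }v\to\infty.
\end{equation}
\end{definition}

The first condition in \eqref{eq:ode} is the radial equilibrium equation. The second says that the cavity is free of traction. We assume that a cavitating branch is given; for the densities \eqref{eq:model} we construct it in Section \ref{sec:examples}. For $\lambda>\lc$, Ball's solution $y_\lambda\in\mathcal Y_\lambda(B)$ is defined by
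\begin{equation}\label{eq:ylambda}
y_\lambda(x)=vx\quad\text{for}\quad|x|=R_\lambda(v)\coloneqq\exp\Big(-\int_\lambda^v\frac{\mathrm dr}{r-w(r)}\Big),\qquad v\ge\lambda .
\end{equation}
Its principal stretches are $(v,\dots,v,w(v))$, and it opens a cavity of radius
\begin{equation}\label{eq:radius}
\lambda\exp\Big(-\int_\lambda^\infty\frac{w(r)}{r(r-w(r))}\d r\Big)>0 .
\end{equation}
For $\lambda\le\lc$ we set $y_\lambda\coloneqq\lambda\,\id$, and we extend $w$ and $S$ by putting $w(v)\coloneqq v$ for $v\le\lc$. By Lemma \ref{lem:radial} below, $y_\lambda$ minimizes \eqref{eq:energy} among radial maps, and its energy is $E(\lambda)|B|$, where
\[
E(v)\coloneqq\Phi(v,\dots,v,w(v))+(v-w(v))S(v).
\]

For $v>\lc$ we define
\[
\mu(v)\coloneqq\frac{v\Phi_1-w\Phi_N}{v-w},\qquad\Lambda(v)\coloneqq\frac{\mu'(v)}{v}+\frac{\omega(v)}{v-w},
\]
where
\[
\omega\coloneqq0\quad\text{if }N=2,\qquad\omega\coloneqq\Phi_{11}-\Phi_{12}-\frac wv\,\frac{\Phi_1-\Phi_3}{v-w}\quad\text{if }N=3 .
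\]
By the symmetry of $\Phi$, the function $\mu$ is smooth up to $\lc$. Moreover $\mu\ge0$. This is the Baker--Ericksen inequality, a classical consequence of rank-one convexity \cite{silhavy}.

The competitors that break symmetry belong to a very small class.

\begin{definition}[Simple deformations]\label{def:simple}
Let $A$ be a positive diagonal matrix. We write $y\in\mathcal S_A(\Omega)$ if there are a bi-Lipschitz homeomorphism $\tilde y$ of $\R^N$, equal to $Ax$ outside $\Omega$, and finitely many disjoint balls $B(a_i,r_i)\subset\Omega$ such that:
\begin{enumerate}[\rm(i)]
\item $y=\tilde y$ outside the balls;
\item on $B(a_i,r_i)$ we have $\tilde y(x)=\xi_i+\lambda_i(x-a_i)$ and $y(x)=\xi_i+r_i\,y_{\lambda_i}((x-a_i)/r_i)$, for some $\xi_i\in\R^N$ and $\lambda_i>\lc$.
\end{enumerate}
\end{definition}

Such a map belongs to $W^{1,p}$ for all $p<N$. It is a locally bi-Lipschitz homeomorphism away from the points $a_i$, at which it opens spherical cavities. In particular, it satisfies condition (INV) of \cite{ms}.

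\subsection{Main results}
We begin with the necessary condition.

\begin{theorem}[Symmetry breaking]\label{thm:breaking}
Suppose that $\Lambda(t)<0$ for some $t>\lc$. Then there is $\lambda_*\in(0,\lc)$ such that, for every $\lambda\in[\lambda_*,t]$ and every $\Omega$, some $y\in\mathcal S_{\lambda I}(\Omega)$ satisfies
\[
\int_\Omega W(Dy)\d x<E(\lambda)|\Omega| .
\]
In particular, no radial map minimizes \eqref{eq:energy} at these loads.
\end{theorem}

To state the sufficient condition, let $\det F>0$. There are unique numbers $v(F)\ge s(F)>0$ with
\[
(N-1)v(F)+s(F)=\|F\|_1,\qquad v(F)^{N-1}s(F)=\det F,
\]
see Subsection \ref{subsec:support}. We will assume that
\begin{equation}\label{eq:O}
W(F)\ge\Phi(v(F),\dots,v(F),s(F))\qquad\text{whenever }\det F>0 .
\end{equation}
This is automatic for $N=2$, where $v(F)$ and $s(F)$ are the singular values. For $N=3$, it holds for all densities \eqref{eq:model} by Lemma \ref{lem:powers}.

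\begin{theorem}[Symmetry]\label{thm:symmetry}
Assume \eqref{eq:O} and let $\lambda\ge\lc$. Suppose that $\mu\le\mu(\lambda)$ on $[\lc,\lambda]$ and that $\mu$ is nondecreasing on $[\lambda,\infty)$. Then, for every $\Omega$,
\begin{equation}\label{eq:lb}
\int_\Omega W(Dy)\d x\ge E(\lambda)|\Omega|\qquad\text{for all }y\in\mathcal Y_\lambda(\Omega).
\end{equation}
In particular, $y_\lambda$ is a global minimizer of \eqref{eq:energy}.
\end{theorem}

The two conditions match in the following cases.

\begin{theorem}[Criterion]\label{thm:criterion}
Let $N=2$, or let $N=3$ and suppose that $W(F)$ depends only on $\|F\|_1$ and $\det F$. Then $y_\lambda$ minimizes \eqref{eq:energy} in $\mathcal Y_\lambda(B)$ for every $\lambda>\lc$ if and only if $\mu$ is nondecreasing. For $N=2$, this holds if and only if $S$ is concave on $[\lc,\infty)$.
\end{theorem}

For the densities \eqref{eq:model} we always assume that $h\in C^\infty(0,\infty)$, $h''>0$, $h(0^+)=+\infty$, and $h(J)/J\to+\infty$ as $J\to\infty$.

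\begin{theorem}[Model densities]\label{thm:model}
Every density \eqref{eq:model} has a cavitating branch. Set $\eta_{\rm c}\coloneqq N^{1-p/q}\lc^{2N-p}h''(\lc^N)$.
\begin{enumerate}[\rm(i)]
\item We have $\Lambda<0$ on a right neighborhood of $\lc$, so that Theorem \ref{thm:breaking} applies, in each of the following cases:
\begin{enumerate}[\rm(a)]
\item $N=3$ and $2pq\le q^2+1$, which is true for all $q\ge6$;
\item $N=3$, $q=p\in(2,3)$, and $\eta_{\rm c}<\frac{(p-1)(p-2)}{2(p+1)}$, which is true for $h(J)=J^{1+\varepsilon}+\varepsilon/J$ with $\varepsilon>0$ small;
\item $N=2$, $q=2$, and $2(2p-3)\eta_{\rm c}<2-p$, which is true for all $p\le3/2$.
\end{enumerate}
\item For all $p$, $q$ and $h$, the bound \eqref{eq:lb} holds for all sufficiently large $\lambda$.
\item Let $q=1$, or let $N=2$ and $q=p$. Then \eqref{eq:lb} holds for all $\lambda\ge\lc$. It also holds for $\lambda<\lc$ among maps with $V(y)\ge0$.
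\end{enumerate}
\end{theorem}

Finally, we consider the model of \cite{bf} on $B$, with $N-1<p<N$ and boundary datum $\lambda\,\id$ on $\partial B$. A state is a pair $(A,y)$. Here $A$ is a set of at most $M$ flaw points in a compact set $H\subset B$, and $y\in\mathcal Y_\lambda(B)\cap W^{1,p}$ satisfies (INV) and opens a cavity $C_a$ of positive volume at each $a\in A$. Given $\lambda_{\rm v},\lambda_{\rm p}\ge0$, the energy is
\[
\mathcal E(A,y)\coloneqq\int_BW(Dy)\d x+\lambda_{\rm v}\sum_{a\in A}|C_a|+\lambda_{\rm p}\sum_{a\in A}\per(C_a).
\]
We let $\mathcal Q$ be the class of states of \cite{bf} with $\sum_{a\in A}|C_a|=V(y)$. This last requirement rules out cavitation at the boundary; compare \cite{ms,ss.flaw}.

\begin{theorem}[Surface energy]\label{thm:surface}
Let $W$ be as in \eqref{eq:model} with $N-1<p<N$.
\begin{enumerate}[\rm(i)]
\item Let $q=1$, or let $N=2$ and $q=p$. Let $M\ge1$ and $0\in H$. For all $\lambda>0$ and $\lambda_{\rm v},\lambda_{\rm p}\ge0$, the minimum of $\mathcal E$ on $\mathcal Q$ is attained at a radial map. If $\lambda_{\rm p}>0$, every minimizer has at most one cavity, and this cavity is a ball up to a null set.
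\item In the situation of Theorem \ref{thm:breaking}, let $\lambda\in[\lambda_*,t]$. If $M$ and $H$ are large enough and $\lambda_{\rm v},\lambda_{\rm p}$ are small enough, then no radial map minimizes $\mathcal E$.
\end{enumerate}
\end{theorem}

\section{Preliminaries}\label{sec:prelim}

\subsection{Radial deformations}
Differentiating $E$ and $T$ and using \eqref{eq:ode}, we find
\begin{equation}\label{eq:ids}
E'=NS\ \text{ on }(0,\infty),\qquad\mu=S-\frac{vS'}{N-1}\quad\text{and}\quad T'=-\frac{(N-1)\mu}{v^N}\ \text{ on }[\lc,\infty).
\end{equation}
As $v\to\lc^+$, the quotient $(\Phi_1-\Phi_N)/(v-w)$ tends to $\Phi_{11}-\Phi_{12}$. Hence \eqref{eq:ode} and $\Phi_{NN}>0$ give
\begin{equation}\label{eq:atc}
w'(\lc^+)=-(N-1),\qquad\mu(\lc)=S(\lc)+\lc(\Phi_{11}-\Phi_{12}).
\end{equation}
The convexity of $\Phi$ in its last variable yields
\begin{equation}\label{eq:tangent}
\Phi(v,\dots,v,s)\ge E(v)+S(v)(s-v)\qquad\text{for all }v,s>0,
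\end{equation}
with equality for $s=w(v)$. The next lemma is the field-theory argument of \cite{siva.field}.

\begin{lemma}[Radial minimality]\label{lem:radial}
Every radial $y\in\mathcal Y_\lambda(B)$ satisfies $\int_BW(Dy)\d x\ge E(\lambda)|B|$, with equality for $y=y_\lambda$.
\end{lemma}
\begin{proof}
If $\rho(0)=0$, then $(Dy,\det Dy)$ has mean value $(\lambda I,\lambda^N)$. By Jensen's inequality and \eqref{eq:tangent}, the energy is at least $W(\lambda I)|B|\ge E(\lambda)|B|$. Both inequalities are equalities for $y_\lambda$ when $\lambda\le\lc$.

If $\rho(0)>0$, put $v=\rho(R)/R$. By \eqref{eq:ids} and \eqref{eq:tangent},
\[
\frac{\mathrm d}{\mathrm dR}\big(R^NE(v)\big)=NR^{N-1}\big(E(v)+S(v)(\rho'-v)\big)\le NR^{N-1}\Phi(v,\dots,v,\rho'),
\]
with equality for $y_\lambda$. Since $T\to0$, we have $E(v)=o(v^N)$, so that $R^NE(v)\to0$ as $R\to0$. We conclude by integrating over $(0,1)$.
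\end{proof}

\subsection{Supporting functions}\label{subsec:support}
For $t>0$ and $\det F>0$, set
\[
G_t(F)\coloneqq t^{N-1}\|F\|_1-(N-1)t^N-\det F .
\]
On $[\|F\|_1/N,\infty)$, the function $t\mapsto G_t(F)$ decreases strictly from a nonnegative value to $-\infty$. Its zero in this interval is $v(F)$, and $s(F)=\|F\|_1-(N-1)v(F)$.

For $t\ge\lc$, set $b(t)\coloneqq t^{1-N}(S(t)-\mu(t))$ and
\[
P_t(F)\coloneqq E(t)+\mu(t)\big(\|F\|_1-Nt\big)+b(t)\big(\det F-t^N\big).
\]
Then
\begin{equation}\label{eq:Pline}
P_t(\diag(t,\dots,t,s))=E(t)+S(t)(s-t),
\end{equation}
and \eqref{eq:ids} gives
\begin{equation}\label{eq:dP}
b'(t)=-t^{1-N}\mu'(t),\qquad\partial_tP_t(F)=t^{1-N}\mu'(t)\,G_t(F).
\end{equation}

\begin{lemma}[Supporting functions]\label{lem:support}
Assume \eqref{eq:O}. If $\det F>0$ and $r=\max\{v(F),\lc\}$, then $W(F)\ge P_r(F)$.
\end{lemma}
\begin{proof}
The function $P_r$ depends only on $\|F\|_1$ and $\det F$. So if $r=v(F)$, the claim follows from \eqref{eq:O}, \eqref{eq:tangent} and \eqref{eq:Pline}.

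Let $r=\lc>v(F)$. We may take $F$ positive and diagonal. A subgradient of $\widehat W$ at $(rI,r^N)$ provides, for all such matrices, the inequality
\begin{equation}\label{eq:subgrad}
W(F)\ge W(rI)+c_1(\|F\|_1-Nr)+c_2(\det F-r^N),\qquad c_1+c_2r^{N-1}=S(r).
\end{equation}
Here the coefficients of the diagonal entries coincide because both sides have the same gradient at $rI$. The right-hand side of \eqref{eq:subgrad} equals $P_r(F)+(c_1-\mu(r))r^{1-N}G_r(F)$.

Test \eqref{eq:subgrad} with the diagonal entries $r+\delta$, $r-\delta$, and $r$ if $N=3$. Letting $\delta\to0$ gives $\Phi_{11}-\Phi_{12}\ge-c_2r^{N-2}$. By \eqref{eq:atc}, this means $\mu(r)\ge c_1$. Since $G_r(F)\le0$, the claim follows.
\end{proof}

\subsection{Simple deformations}
For positive diagonal $A$, define
\[
W^*(A)\coloneqq\inf\Big\{\frac1{|B|}\int_BW(Dy)\d x:\ y\in\mathcal S_A(B)\Big\}.
\]
This number is finite. Clearly $W^*\le W$ and $W^*(\lambda I)\le E(\lambda)$. The following properties are standard.

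\begin{lemma}[Covering and lamination]\label{lem:Wstar}
\leavevmode
\begin{enumerate}[\rm(i)]
\item For every $\Omega$, we have $\inf_{y\in\mathcal S_A(\Omega)}\int_\Omega W(Dy)\d x\le W^*(A)|\Omega|$.
\item $W^*$ is convex in each diagonal entry.
\item If $\lc<\lambda<t$, then $W^*(\lambda I)\le E(\lambda)-R_\lambda(t)^N\big(E(t)-W^*(tI)\big)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that a simple deformation equals $A'x+c$ on an open set $\Omega'$ disjoint from its balls, with $A'$ positive and diagonal. Replacing it there by $z+c$, where $z\in\mathcal S_{A'}(\Omega')$, gives again a simple deformation. Indeed, the new homeomorphism is $\tilde y\circ((A')^{-1}\tilde z)$. Claim (i) follows by filling all but an arbitrarily small part of $\Omega$ with finitely many disjoint balls and inserting rescaled almost minimizers.

For (ii), let $A=(1-\vartheta)A'+\vartheta A''$ with $A'-A''=\kappa\,e_i\otimes e_i$. Let $\zeta$ be a periodic sawtooth function with slope $\vartheta\kappa$ on a fraction $1-\vartheta$ of the period and slope $-(1-\vartheta)\kappa$ on the rest. Take $\chi\in C_c^\infty(B;[0,1])$ with $\chi=1$ on $B(0,r)$, and set
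\[
y_k(x)\coloneqq Ax+k^{-1}\chi(x)\zeta(kx_i)e_i .
\]
The gradient of $y_k$ lies within $O(1/k)$ of the segment $[A',A'']$. For large $k$, the map $y_k$ is therefore strongly monotone, hence a bi-Lipschitz homeomorphism of $\R^N$. In $B(0,r)$ it is affine on finitely many slabs, with gradient $A'$ or $A''$. We apply (i) in these slabs, and let first $k\to\infty$ and then $r\to1$.

For (iii), note that on the ball of radius $R_\lambda(t)$ the map $y_\lambda$ is a rescaled copy of $y_t$. We replace it there by $tx$ and apply (i).
\end{proof}

\section{A sharp inequality for the determinant}\label{sec:L}

For $t>0$ and $F\in\RNN$, let $\ell_t(F)\coloneqq t^{N-1}\|F\|_1-(N-1)t^N$ and
\[
L_t(F)\coloneqq\begin{cases}\max\{\det F,\ell_t(F)\}&\text{if }\|F\|_1\le Nt,\\ \ell_t(F)&\text{if }\|F\|_1>Nt.\end{cases}
\]
The function $L_t$ has linear growth. It is continuous, because $\det F\le t^N=\ell_t(F)$ when $\|F\|_1=Nt$. If $\det F>0$, then $L_t(F)>0$ and
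\begin{equation}\label{eq:LG}
L_t(F)=\det F+G_t(F)\ \text{ for }t<v(F),\qquad L_t(F)=\det F\ \text{ for }t\ge v(F).
\end{equation}
For $N=2$ and $\det F>0$, the function $L_1$ is \v{S}ver\'ak's function.

\begin{proposition}[Determinant inequality]\label{prop:L}
If $0<\lambda\le t$ and $y\in\lambda\,\id+W_0^{1,1}(\Omega;\R^N)$, then
\[
\int_\Omega L_t(Dy)\d x\ge\lambda^N|\Omega| .
\]
\end{proposition}

The proof relies on the following convex body.

\begin{lemma}[The constraint set]\label{lem:K}
The set
\[
K\coloneqq\big\{H\in\RNN:\ \|H\|_\infty\le2,\ |H|^2+(N-2)\det H\le2(N-1)\big\}
\]
is compact and convex, and it contains $\lambda I$ for $0<\lambda\le1$. Moreover:
\begin{enumerate}[\rm(i)]
\item $\det H\le1$ and $\|H+\cof H\|_\infty\le2$ for all $H\in K$;
\item $|H|^2+(N-2)\det H=2(N-1)$ for all $H\in\partial K$.
\end{enumerate}
\end{lemma}
\begin{proof}
All quantities involved are invariant under left and right multiplication by $SO(N)$. So we may check them on matrices $H=\diag(h_1,\dots,h_N)$ with real entries. For $N=2$, the set $K$ is the ball $\{|H|^2\le2\}$ and $H+\cof H=(h_1+h_2)I$, and all claims are clear.

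Let $N=3$. Consider the quadratic form $X\mapsto|X|^2-H:\cof X$ on $\R^{3\times3}$. It splits into three blocks of the type $X_{23}^2+X_{32}^2+h_1X_{23}X_{32}$ and one block in $(X_{11},X_{22},X_{33})$. The matrix of the last block has unit diagonal, off-diagonal entries $-h_i/2$, and determinant $1-(|H|^2+\det H)/4$. By inspection of the principal minors, the form is nonnegative if and only if $H\in K$. Since the form is affine in $H$, the set $K$ is convex.

If $|h_1|=2$, then $|H|^2+\det H=4+(h_2\pm h_3)^2\ge4$. Thus every $H\in K$ with $|H|^2+\det H<4$ is an interior point, which proves (ii).

For (i), the bound on the determinant follows from $|H|^2\ge3|\det H|^{2/3}$. Next,
\[
(2+h_1)h_2h_3\le h_2^2+h_3^2+h_1h_2h_3\le4-h_1^2 .
\]
Hence $h_1+h_2h_3\le2$ if $h_1>-2$. The same is true if $h_1=-2$, since $h_2h_3\le4$. Changing the signs of $h_1$ and $h_2$ preserves $K$, so $|h_1+h_2h_3|\le2$. The other two entries of $H+\cof H$ are treated in the same way.
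\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:L}]
By scaling, we may take $t=1$ and write $L=L_1$. By density, we may take $y=\lambda\,\id+u$ with $u\in C_c^\infty(\Omega;\R^N)$. We extend $u$ periodically from a cube $Q\supset\Omega$ and put $F\coloneqq\lambda I+Du$. Since $L(\lambda I)=\lambda^N$, it suffices to prove that $\int_QL(F)\d x\ge\lambda^N|Q|$.

\emph{Step 1: a pointwise bound.} For matrices $F$ and $H$, define
\[
Z(F,H)\coloneqq\det H+\tfrac12(H+\cof H):(F-H).
\]
If $H\in\partial K$, then Lemma \ref{lem:K} gives
\begin{equation}\label{eq:Z1}
Z(F,H)=\tfrac12(H+\cof H):F-(N-1)\le\ell_1(F)\le L(F).
\end{equation}
If $F\in K$, then either $\|F\|_1\le N$ or $\ell_1(F)>1\ge\det F$. In both cases
\begin{equation}\label{eq:Z2}
Z(F,F)=\det F\le L(F).
\end{equation}

\emph{Step 2: penalized projection.} Let $s_K$ be the support function of $K$, and set
\[
\Psi(H)\coloneqq\int_{\{|Y|=1\}}\big(H:Y-s_K(Y)\big)_+^4\d Y .
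\]
Then $\Psi$ is convex, of class $C^2$, and vanishes exactly on $K$. It satisfies $\Psi(H)\ge c|H|^4-C$ and $|D^2\Psi(H)|\le C(1+|H|^2)$. For $k\in\mathbb N$, let $\varphi$ minimize
\[
\int_Q\tfrac12|\varphi-u|^2+k\,\Psi(\lambda I+D\varphi)\d x
\]
among periodic maps of class $W^{1,4}$. Put $H_k\coloneqq\lambda I+D\varphi$ and $\Sigma\coloneqq kD\Psi(H_k)\in L^{4/3}$. Comparison with $\varphi=0$ shows that
\begin{equation}\label{eq:pen}
\int_Q\Psi(H_k)\d x\to0\qquad\text{as }k\to\infty .
\end{equation}
The Euler--Lagrange equation is $\operatorname{div}\Sigma=\varphi-u$. Write $\delta_zf\coloneqq f(\cdot+z)-f$ and test the equation with $\delta_{-z}\delta_z\varphi$. By the convexity of $\Psi$,
\begin{equation}\label{eq:dq}
0\le\int_Q\delta_z\Sigma:\delta_zH_k\d x=\int_Q\delta_z(u-\varphi)\cdot\delta_z\varphi\d x\le\frac14\int_Q|\delta_zu|^2\d x\le C|z|^2 .
\end{equation}
We divide by $|z|^2$, let $z\to0$ along each coordinate axis, and sum. Since $F-H_k$ has zero mean, this gives $\int_QH_k:(F-H_k)\d x\ge0$. The Piola identity gives $\int_Q\cof H_k:(F-H_k)\d x=0$ and $\int_Q\det H_k\d x=\lambda^N|Q|$. Therefore
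\begin{equation}\label{eq:Zint}
\int_QZ(F,H_k)\d x\ge\lambda^N|Q| .
\end{equation}

\emph{Step 3: the contact set.} We claim that $H_k=F$ almost everywhere on $\{H_k\in K\}$. Write $\delta_z\Sigma=\mathbb A\,\delta_zH_k$ with $\mathbb A\coloneqq k\int_0^1D^2\Psi(H_k+s\,\delta_zH_k)\d s$. The operator $\mathbb A$ is symmetric and nonnegative, and it is bounded in $L^2(Q)$ uniformly in $z$. Hence $|\delta_z\Sigma|^2\le|\mathbb A|\,\delta_z\Sigma:\delta_zH_k$. H\"older's inequality and \eqref{eq:dq} yield $\|\delta_z\Sigma\|_{L^{4/3}}\le C_k|z|$, so that $\Sigma\in W^{1,4/3}$.

The gradient of a Sobolev map vanishes almost everywhere on its zero set. On $\{H_k\in K\}$ we have $\Sigma=0$. So almost everywhere on this set $\varphi-u=\operatorname{div}\Sigma=0$, and then also $D\varphi=Du$.

\emph{Step 4: conclusion.} Where $H_k\in K$, we use Step 3 and \eqref{eq:Z2}. Elsewhere, we apply \eqref{eq:Z1} to the point of $K$ nearest to $H_k$. Since $F$ is bounded and $Z$ is at most cubic, for every $\varepsilon>0$ we obtain
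\[
Z(F,H_k)\le L(F)+C(1+|H_k|^2)\dist(H_k,K)\le L(F)+\varepsilon+C_\varepsilon\Psi(H_k)
\]
almost everywhere, with constants independent of $k$. The result follows from \eqref{eq:pen} and \eqref{eq:Zint}.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{Symmetry breaking}

\begin{proof}[Proof of Theorem \ref{thm:breaking}]
By Lemma \ref{lem:Wstar}(i), it suffices to show that $W^*(\lambda I)<E(\lambda)$.

\emph{Step 1: a laminate.} Let $\varepsilon>0$ be small. For $k=0,\dots,N$, let $A_k$ be the diagonal matrix whose first $k$ entries equal $t+\varepsilon$ and whose other entries equal $t$. For $k\ge1$, put
\[
t_k\coloneqq t+\frac{k-1}{N-1}\,\varepsilon ,
\]
and let $C_k$ be obtained from $A_k$ by changing the $k$-th entry to $w(t_k)$. The other $N-1$ entries of $C_k$ have mean $t_k$. Since $w(t_k)<t$, we have
\[
A_{k-1}=(1-\vartheta_k)A_k+\vartheta_kC_k,\qquad\vartheta_k\coloneqq\frac{\varepsilon}{t+\varepsilon-w(t_k)}\in(0,1),
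\]
and these three matrices differ only in the $k$-th entry. Applying Lemma \ref{lem:Wstar}(ii) $N$ times gives
\[
W^*(tI)\le\theta_0E(t+\varepsilon)+\sum_{k=1}^N\theta_kW(C_k),
\]
where $\theta_0\coloneqq\prod_j(1-\vartheta_j)$ and $\theta_k\coloneqq\vartheta_k\prod_{j<k}(1-\vartheta_j)$. Note that
\[
\theta_0=1+O(\varepsilon),\qquad\theta_k=\frac{\varepsilon}{t-w(t)}+O(\varepsilon^2)\quad\text{for }k\ge1 .
\]
On positive diagonal matrices, $P_t$ is affine in each entry. Hence $E(t)=P_t(tI)=\theta_0P_t(A_N)+\sum_k\theta_kP_t(C_k)$. Since $E(t+\varepsilon)=P_{t+\varepsilon}(A_N)$, subtraction yields
\begin{equation}\label{eq:three}
W^*(tI)-E(t)\le\theta_0(P_{t+\varepsilon}-P_t)(A_N)+\sum_{k=1}^N\theta_k(P_{t_k}-P_t)(C_k)+\sum_{k=1}^N\theta_k(W-P_{t_k})(C_k).
\end{equation}

\emph{Step 2: expansion.} For $r\in[t,t+\varepsilon]$, Taylor's formula gives
\begin{align*}
G_r(A_N)&=-\tfrac12N(N-1)\,t^{N-2}(t+\varepsilon-r)^2+O(\varepsilon^3),\\
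G_r(C_k)&=(N-1)\,t^{N-2}(t-w(t))(t_k-r)+O(\varepsilon^2).
\end{align*}
By \eqref{eq:dP}, the first two terms on the right-hand side of \eqref{eq:three} add up to
\[
\frac{\mu'(t)}{t}\Big(-\frac{N(N-1)}6\,\varepsilon^3+\frac{N-1}{2}\,\varepsilon\sum_{k=1}^N(t_k-t)^2\Big)+O(\varepsilon^4)=\frac{N\varepsilon^3}{12}\,\frac{\mu'(t)}t+O(\varepsilon^4).
\]
Now consider the third term. Unless $N=3$ and $k=2$, the entries of $C_k$ are $t_k,\dots,t_k,w(t_k)$ up to order, and $W(C_k)=P_{t_k}(C_k)$. In the remaining case they are $t_2+\varepsilon/2$, $t_2-\varepsilon/2$ and $w(t_2)$. Then
\[
(W-P_{t_2})(C_2)=\frac{\varepsilon^2}{4}\big(\Phi_{11}-\Phi_{12}+bw\big)\Big|_{v=t_2}+O(\varepsilon^3)=\frac{\varepsilon^2}4\,\omega(t)+O(\varepsilon^3),
\]
because $b=-(\Phi_1-\Phi_3)/(v(v-w))$. Altogether, in both dimensions,
\[
W^*(tI)-E(t)\le\frac N{12}\,\Lambda(t)\,\varepsilon^3+O(\varepsilon^4).
\]
Thus $W^*(tI)<E(t)$. By Lemma \ref{lem:Wstar}(iii), we have $W^*(\lambda I)<E(\lambda)$ for all $\lambda\in(\lc,t]$.

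\emph{Step 3: loads below $\lc$.} By \eqref{eq:atc},
\[
\frac1{v-w(v)}=\frac1{N(v-\lc)}+O(1)\qquad\text{on }(\lc,t].
\]
Hence $R_{\lc+\tau}(t)^N$ is comparable to $\tau$ for small $\tau>0$. Lemma \ref{lem:Wstar}(iii) and \eqref{eq:tangent} provide $c>0$ such that
\[
W^*((\lc+\tau)I)\le W((\lc+\tau)I)-c\tau .
\]
Let $\lambda\in[\lc-\tau,\lc]$ and $d\coloneqq\lc+\tau-\lambda\le2\tau$. By separate convexity, $W^*(\lambda I)$ is at most the mean of $W^*$ over the $2^N$ matrices $\diag(\lambda\pm d,\dots,\lambda\pm d)$. One of them is $(\lc+\tau)I$, and at the others we use $W^*\le W$. The linear terms in the Taylor expansion of $W$ cancel in the mean, so
\[
W^*(\lambda I)\le W(\lambda I)+C\tau^2-2^{-N}c\tau .
\]
For small $\tau$, this is less than $W(\lambda I)=E(\lambda)$. We take $\lambda_*\coloneqq\lc-\tau$.
\end{proof}

For $N=2$, the mechanism has a simple form. The right-hand side of \eqref{eq:three} is then exactly
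\[
(1-\vartheta_1)\Big(2\int_t^{t+\varepsilon}S(r)\d r-\varepsilon\big(S(t)+S(t+\varepsilon)\big)\Big).
\]
So the laminate replaces the integral of $S$ by the trapezoidal rule, and it gains energy where $S$ is strictly convex.

\subsection{Symmetry}

\begin{proof}[Proof of Theorem \ref{thm:symmetry}]
\emph{Step 1: the calibration.} For $v\ge\lambda$, the monotonicity of $\mu$ and \eqref{eq:ids} give
\[
0\le v^{1-N}\mu(v)\le(N-1)\int_v^\infty r^{-N}\mu(r)\d r=T(v).
\]
Hence $b(v)\to0$ as $v\to\infty$. By \eqref{eq:dP}, the nonnegative measure $\mathrm d\nu\coloneqq t^{1-N}\mu'(t)\d t$ on $(\lambda,\infty)$ has total mass $b(\lambda)$. For $\det F>0$, define
\[
U(F)\coloneqq E(\lambda)+\mu(\lambda)\big(\|F\|_1-N\lambda\big)+\int_\lambda^\infty\big(L_t(F)-\lambda^N\big)\d\nu(t).
\]
Let $y\in\mathcal Y_\lambda(\Omega)$. Then $\int_\Omega\|Dy\|_1\d x\ge\int_\Omega\operatorname{div}y\d x=N\lambda|\Omega|$. Since $\mu(\lambda)\ge0$, Tonelli's theorem and Proposition \ref{prop:L} give
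\[
\int_\Omega U(Dy)\d x\ge E(\lambda)|\Omega| .
\]

\emph{Step 2: we show that $U\le W$.} By \eqref{eq:LG} and \eqref{eq:dP},
\[
U(F)=P_\lambda(F)+\int_\lambda^{\max\{v(F),\lambda\}}G_t(F)\d\nu(t)=P_{\max\{v(F),\lambda\}}(F).
\]
If $v(F)\ge\lambda$, Lemma \ref{lem:support} applies directly. Otherwise, let $r\coloneqq\max\{v(F),\lc\}\le\lambda$. By the same lemma, it suffices to prove that $P_r(F)\ge P_\lambda(F)$.

Set $\gamma(t)\coloneqq-t^{1-N}G_t(F)$. For $t\ge v(F)$ we have $\gamma(t)\ge0$ and $\gamma'(t)=(N-1)(1-t^{-N}\det F)\ge0$. Using \eqref{eq:dP} and integrating by parts,
\[
P_r(F)-P_\lambda(F)=\int_r^\lambda\mu'\gamma\d t=\big(\mu(\lambda)-\mu(r)\big)\gamma(r)+\int_r^\lambda\big(\mu(\lambda)-\mu(t)\big)\gamma'(t)\d t\ge0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
In both cases \eqref{eq:O} holds with equality. Moreover $\omega=0$. Indeed, if $N=3$ and $\Phi=f(\sigma_1+\sigma_2+\sigma_3,\sigma_1\sigma_2\sigma_3)$, then $\Phi_{11}-\Phi_{12}=-w\,\partial_2f$ and $\Phi_1-\Phi_3=-v(v-w)\,\partial_2f$. Thus $\Lambda=\mu'/v$, and the equivalence follows from Theorems \ref{thm:breaking} and \ref{thm:symmetry}. For $N=2$, we have $\mu'=-vS''$ by \eqref{eq:ids}.
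\end{proof}

\section{Examples}\label{sec:examples}

In this section $W$ is given by \eqref{eq:model}. It satisfies (W1) and (W2), because the Schatten norms are convex and $h''>0$. It satisfies \eqref{eq:O} by Lemma \ref{lem:powers}.

\subsection{The radial equation}
Set $z\coloneqq w/v$ and $J\coloneqq v^{N-1}w$, and define
\begin{gather*}
X\coloneqq N-1+z^q,\qquad m\coloneqq\frac{1-z^q}{1-z},\qquad\eta\coloneqq X^{1-p/q}\,v^{2N-p}\,h''(J),\\
\alpha\coloneqq(q-1)z^{q-2}+(p-q)\frac{z^{2q-2}}X,\qquad\beta\coloneqq m-qz^{q-1}+(p-q)\frac{z^{q-1}(1-z^q)}X .
\end{gather*}
We have $\alpha=z^{q-2}\big((q-1)(N-1)+(p-1)z^q\big)/X>0$.

Also $\beta>0$ for $z\in(0,1)$. To see this, write $z=e^{-2x}$. Then $m=z^{(q-1)/2}\sinh(qx)/\sinh x\ge qz^{(q-1)/2}$ and $(1-z^q)/X\le\tanh(qx)\le qx$. Since $p>1$, it follows that
\[
z^{1-q}\beta>q\big(e^{(q-1)x}-1\big)-(q-1)qx\ge0 .
\]

Direct differentiation gives
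\begin{gather*}
\mu=v^{p-1}X^{p/q-1}m,\qquad\frac{\mathrm d}{\mathrm dz}\big(X^{p/q-1}m\big)=\frac{X^{p/q-1}\beta}{1-z},\\
\omega=(N-2)\,v^{p-2}X^{p/q-1}(q-m),\qquad\Phi_{NN}=v^{p-2}X^{p/q-1}(\alpha+\eta),\\
\Phi_{1N}+\frac{\Phi_1-\Phi_N}{v-w}=v^{p-2}X^{p/q-1}\big(\beta+z(\alpha+\eta)\big).
\end{gather*}
Hence the differential equation in \eqref{eq:ode} reads
\begin{equation}\label{eq:wprime}
w'=-(N-1)\Big(z+\frac{\beta}{\alpha+\eta}\Big).
\end{equation}
Its right-hand side is smooth on $(0,\infty)^2$. Since $z'=(w'-z)/v$, along any solution we have
\begin{equation}\label{eq:muprime}
\frac{\mu'}{v^{p-2}X^{p/q-1}}=(p-1)m-\frac{\beta}{1-z}\Big(Nz+\frac{(N-1)\beta}{\alpha+\eta}\Big).
\end{equation}

\begin{lemma}[Existence of the branch]\label{lem:branch}
For $r>0$, the solution $w_r$ of \eqref{eq:wprime} with $w_r(r)=r$ exists on $[r,\infty)$. Along it, $J$ decreases to a positive limit. The limit $\tau(r)\coloneqq\lim_{v\to\infty}T(v)$ exists, is continuous in $r$, and takes every real value. Moreover, $w_r$ is a cavitating branch for $W-\tau(r)\det$, with critical load $r$.
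\end{lemma}
\begin{proof}
Since $w_r'(r)<0$, the solution enters the region $\{z<1\}$. There $J'=-(N-1)v^{N-1}\beta/(\alpha+\eta)<0$. So $J<r^N$ for $v>r$, and the solution stays in that region. The formula for $T'$ in \eqref{eq:ids} uses only the differential equation. Thus
\[
T=v^{p-N}X^{p/q-1}z^{q-1}+h'(J),\qquad T'=-(N-1)v^{-N}\mu,\qquad0<\mu\le Cv^{p-1}.
\]
It follows that $h'(r^N)-Cr^{p-N}\le h'(J)\le h'(r^N)$, with $C$ independent of $r$. As $h'(0^+)=-\infty$, the function $J$ stays away from zero, and the solution is global.

The limit $\tau(r)=\lim_{v\to\infty}h'(J)$ obeys the same bounds. So it tends to $-\infty$ as $r\to0$, and to $+\infty$ as $r\to\infty$. It is continuous by dominated convergence in $\tau(r)=T(r)-(N-1)\int_r^\infty v^{-N}\mu\d v$. Finally, subtracting $\tau(r)\det$ from $W$ leaves \eqref{eq:wprime} unchanged and subtracts $\tau(r)$ from $T$.
\end{proof}

\subsection{Symmetry and symmetry breaking}

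\begin{proof}[Proof of Theorem \ref{thm:model}]
A cavitating branch for $W$ is given by Lemma \ref{lem:branch}, with $\lc$ a zero of $\tau$.

\emph{Step 1: proof of} (i). Put $a\coloneqq q-1$, $d\coloneqq(p-q)/N$ and $\delta\coloneqq1-z$. Then $p-1=a+Nd$ and $a/2+d>0$. By \eqref{eq:atc}, $\delta$ is comparable to $v-\lc$ near $\lc$. We have
\begin{gather*}
\frac mq=1-\frac a2\delta+\frac{a(a-1)}6\delta^2+O(\delta^3),\qquad\alpha+\eta=a+d+\eta_{\rm c}+O(\delta),\\
\frac\beta{q\delta}=\frac a2+d-\Big(\frac{a(a-1)}3+\frac{3ad}2-\frac{dq}N\Big)\delta+O(\delta^2).
\end{gather*}
The quantity $v\Lambda/(v^{p-2}X^{p/q-1})$ equals the right-hand side of \eqref{eq:muprime} plus $(N-2)(q-m)/\delta$. When we insert the expansions, the terms of order zero cancel, and we obtain
\[
\frac{v\Lambda}{v^{p-2}X^{p/q-1}}=(N-1)\,q\,\Theta\,\delta+O(\delta^2),\qquad
\Theta\coloneqq\frac{q^2-1}6+dq-\frac{q\,(a/2+d)^2}{a+d+\eta_{\rm c}} .
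\]
It remains to check that $\Theta<0$. In the three cases we have, respectively,
\[
\Theta<\frac{2pq-q^2-1}6,\qquad\Theta=\frac{p^2-1}6-\frac{p(p-1)^2}{4(p-1+\eta_{\rm c})},\qquad\Theta=p-\frac32-\frac{(p-1)^2}{p+2\eta_{\rm c}} .
\]
These are negative under the stated conditions.

For the example in (b), we have $v^{p-1}\le\mu\le pv^{p-1}$ and $\lc^{p-3}+h'(\lc^3)=T(\lc)=2\int_{\lc}^\infty v^{-3}\mu\d v$. Hence
\[
\frac{p-1}{3-p}\le\lc^{3-p}h'(\lc^3)\le\frac{3(p-1)}{3-p}.
\]
Let $h(J)=J^{1+\varepsilon}+\varepsilon/J$ with $0<\varepsilon<1$. Then $h'\ge1$ on $[1,\infty)$ and $h'\le2$ on $(0,1]$. So $\lc$ stays in a compact subset of $(0,\infty)$ as $\varepsilon\to0$. Since $h''\to0$ locally uniformly, we get $\eta_{\rm c}\to0$.

\emph{Step 2: proof of} (ii). As $v\to\infty$, the function $J$ has a positive limit. Hence $z\to0$ and $\eta\to\infty$, while $\beta$ stays bounded. The right-hand side of \eqref{eq:muprime} therefore tends to $p-1>0$. Since also $\mu\to\infty$, Theorem \ref{thm:symmetry} applies for all large $\lambda$.

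\emph{Step 3: monotonicity of $\mu$ in case} (iii). The right-hand side of \eqref{eq:muprime} increases with $\eta$. So it suffices to show that it is nonnegative for $\eta=0$.

If $q=1$, then $m=1$, $\alpha=(p-1)/X$ and $\beta=(1-z)\alpha$, and its value for $\eta=0$ is zero.

If $N=2$ and $q=p$, put $n\coloneqq(1-z^a)/(1-z)$. Then $\beta=n-az^a$ and $\alpha=az^{a-1}$. For $\eta=0$, the right-hand side of \eqref{eq:muprime} equals $(a-n^2/\alpha)/(1-z)$. Writing $z=e^{-2x}$ and using $0<a<1$, we find $n=z^{(a-1)/2}\sinh(ax)/\sinh x\le az^{(a-1)/2}$. Thus $n^2\le a\alpha$, as required.

So $\mu$ is nondecreasing along every solution $w_r$. By Theorem \ref{thm:symmetry}, the bound \eqref{eq:lb} holds for $\lambda\ge\lc$.

\emph{Step 4: prescribed cavity volume in case} (iii). Fix $\lambda>0$. For $r\in(0,\lambda)$, let $y_{\lambda,r}$ be given by \eqref{eq:ylambda} with $w=w_r$, and let $\rho_r$ be its cavity radius \eqref{eq:radius}. Set $y_{\lambda,\lambda}\coloneqq\lambda\,\id$ and $\rho_\lambda\coloneqq0$.

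Since $w_r(v)\le r^Nv^{1-N}$, the function $r\mapsto\rho_r$ is continuous on $(0,\lambda)$ by dominated convergence. By Fatou's lemma and \eqref{eq:atc}, we have $\rho_r\to0$ as $r\to\lambda$. Finally, $\det Dy_{\lambda,r}\le r^N$ gives $\rho_r^N\ge\lambda^N-r^N$. Hence $\rho_r$ takes every value in $[0,\lambda)$.

Let $y\in\mathcal Y_\lambda(\Omega)$ with $V(y)\ge0$, and choose $r$ with $\rho_r^N=V(y)/|\Omega|$. Then $\det Dy$ and $\det Dy_{\lambda,r}$ have the same mean value. By Lemma \ref{lem:branch} and Step 3, we may apply Theorem \ref{thm:symmetry} to $W-\tau(r)\det$, which is again of the form \eqref{eq:model}. The determinant terms cancel, and we obtain
\begin{equation}\label{eq:fixedvol}
\frac1{|\Omega|}\int_\Omega W(Dy)\d x\ge\frac1{|B|}\int_BW(Dy_{\lambda,r})\d x .
\end{equation}
By Lemma \ref{lem:radial}, the right-hand side is at least $E(\lambda)$. This completes the proof of (iii).
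\end{proof}

\subsection{Cavities with surface energy}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
For (i), let $(A,y)\in\mathcal Q$, and choose $r\in(0,\lambda]$ with $V(y)=\rho_r^N|B|$. By the isoperimetric inequality and concavity,
\[
\sum_{a\in A}\per(C_a)\ge N|B|^{1/N}\sum_{a\in A}|C_a|^{1-1/N}\ge N|B|\rho_r^{N-1}.
\]
Equality holds throughout only if there is at most one cavity and it is a ball. Together with \eqref{eq:fixedvol}, this gives
\[
\mathcal E(A,y)\ge f(r)\coloneqq\int_BW(Dy_{\lambda,r})\d x+\lambda_{\rm v}|B|\rho_r^N+\lambda_{\rm p}N|B|\rho_r^{N-1}.
\]
The number $f(r)$ is the energy of the radial state given by $y_{\lambda,r}$, which belongs to $\mathcal Q$. By Lemma \ref{lem:radial} applied to $W-\tau(r)\det$, it is a continuous function of $w_r(\lambda)$, $\tau(r)$ and $\rho_r$. So $f$ is continuous on $(0,\lambda]$. For small $r$ we have $f(r)\ge h(r^N)|B|$, which tends to $+\infty$ as $r\to0$. Thus $f$ attains its minimum, and this is the minimum of $\mathcal E$. If $\lambda_{\rm p}>0$, every minimizer must give equality in the perimeter estimate.

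For (ii), take $y\in\mathcal S_{\lambda I}(B)$ from Theorem \ref{thm:breaking}, and let $A$ be the set of centers of its balls. Then $(A,y)\in\mathcal Q$ as soon as $A\subset H$ and $A$ has at most $M$ points. Its cavities have finite total volume and perimeter. Hence $\mathcal E(A,y)<E(\lambda)|B|$ for small $\lambda_{\rm v}$ and $\lambda_{\rm p}$. By Lemma \ref{lem:radial}, every radial state has energy at least $E(\lambda)|B|$.
\end{proof}

\section*{Appendix: Power sums with prescribed sum and product}
\setcounter{theorem}{0}
\renewcommand{\thetheorem}{A.\arabic{theorem}}

The following fact is a case of the equal variable method \cite{cirtoaje}. We include a short proof.

\begin{lemma}\label{lem:powers}
Let $\sigma_1\ge\sigma_2\ge\sigma_3>0$ and $v\ge s>0$. Suppose that $\sigma_1+\sigma_2+\sigma_3=2v+s$ and $\sigma_1\sigma_2\sigma_3=v^2s$. Then $\sigma_1^q+\sigma_2^q+\sigma_3^q\ge2v^q+s^q$ for all $q\ge1$.
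\end{lemma}
\begin{proof}
Set $\pi_\kappa(x)\coloneqq(x-v)^2(x-s)-\kappa x$. The $\sigma_i$ are the roots of $\pi_k$ for some $k\in\R$. Since $\sigma_1\ge s$, we have $k\ge0$, and we may assume $k>0$. Then $\pi_k(v)<0$ and $v\ge\sigma_3$, so that $\sigma_2<v$.

For $0<\kappa<k$ we have $\pi_\kappa(0)<0<\pi_\kappa(\sigma_2)$ and $\pi_\kappa(v)<0$. Hence $\pi_\kappa$ has three distinct positive roots $x_i(\kappa)$, and
\[
\frac{\mathrm d}{\mathrm d\kappa}\sum_{i=1}^3x_i^q=q\sum_{i=1}^3\frac{x_i^q}{\prod_{j\ne i}(x_i-x_j)} .
\]
The last sum is a second divided difference of the convex function $x^q$, so it is nonnegative. The claim follows by comparing $\kappa=0$ with $\kappa=k$.
\end{proof}

\end{document}
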